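\documentclass[11pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\alph{enumi})}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Grass}{Grass}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\Qp}{{\mathbb{Q}_p}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\Kb}{{K_0^{\rm alg}}}
\newcommand{\BdR}{B_{\rm dR}}
\newcommand{\an}{{\rm an}}
\newcommand{\gen}{{\rm gen}}
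\newcommand{\Ol}{\Omega^{\log}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{On transcendence in $p$-adic period spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The theorem of Colmez and Fontaine decides admissibility at the algebraic points of a $p$-adic flag variety, and it can fail at transcendental points. We determine how transcendental such a point must be. For any reductive group, basic isocrystal and minuscule cocharacter we prove that, away from the rational hypersurfaces of a fixed degree, the Newton strata are transversal to every algebraic subvariety defined over a $p$-adic field. There a point in a stratum of codimension $d$ has transcendence degree at least $d$, and this is optimal. In Hartl's example $\Grass(2,5)$, a subvariety lies in the image of the period morphism if and only if its codimension is at least two.

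\medskip
\begin{center}\bfseries R\'esum\'e\end{center}

\noindent
Dans le cas basique et minuscule, nous montrons qu'en dehors des hypersurfaces rationnelles d'un degr\'e fix\'e, les strates de Newton d'une vari\'et\'e de drapeaux sont transverses \`a toute sous-vari\'et\'e alg\'ebrique d\'efinie sur un corps $p$-adique. Le degr\'e de transcendance d'un point y est donc minor\'e par la codimension de sa strate, et cette borne est optimale.
\end{abstract}

\section{A question on the admissible locus}

Let $K_0:=W(\mathbb{F}_p^{\rm alg})[\frac1p]$ and let $C_0$ be the completion of $\Kb$. Throughout, $C$ is an arbitrary algebraically closed, complete, rank one valued extension of $C_0$. Fix a connected reductive group $G$ over $\Qp$, a basic element $b\in G(K_0)$, and a conjugacy class $\mu$ of minuscule cocharacters with field of definition $E$. Let $J$ be the inner form of $G$ defined by $b$, and let $\CF$ be the flag variety of $(J,\mu)$ over $E$, with a fixed projective embedding. Over $EK_0$ it is the flag variety of Rapoport and Zink \cite{RZ}. We write $\CF^\an$ for the Berkovich space of $\CF_{C_0}$.

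A point $L\in\CF(C)$ defines a modification $\CE_L$ of the $G$-bundle $\CE_b$ on the Fargues-Fontaine curve $X$. The isomorphism class of $\CE_L$ divides $\CF^\an$ into \emph{Newton strata}. If $\nu_L$ is the Newton point of $\CE_L$, the stratum of $L$ has codimension
\[
d(L)\;:=\;\langle2\rho,\nu_L\rangle\,;
\]
see \cite{CS,CFS}. For $G=\GL_h$ this is $\sum_{i<j}|\lambda_i-\lambda_j|$, where $\lambda_1,\dots,\lambda_h$ are the slopes of $\CE_L$. If $b\in B(G,\mu)$, the stratum $d(L)=0$ is the \emph{admissible locus}. For Barsotti-Tate groups it is the image of the period morphism, by Hartl \cite{Hartl} and Faltings \cite{Faltings}.

Let $Z_L$ be the Zariski closure of $L$ over $\Kb$, and put $\trdeg L:=\dim Z_L$. This is the transcendence degree over $K_0$ of the coordinates of $L$.

\begin{theorem}\label{ThmCF} (Colmez-Fontaine \cite{CF})\\
A weakly admissible point with $\trdeg L=0$ is admissible.
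\end{theorem}

Hartl \cite[Example 3.6]{Hartl} and Genestier-Lafforgue found weakly admissible points which are not admissible. Chen, Fargues and Shen \cite{CFS} proved that such points exist unless $(G,\mu)$ is fully Hodge-Newton decomposable, and Viehmann \cite{Viehmann} determined the strata in which they occur. These results do not say where the points lie with respect to the algebraic geometry of $\CF$.

\begin{problem}
How do the Newton strata meet a given subvariety of $\CF$ over $\Kb$? In particular, up to which transcendence degree does Theorem~\ref{ThmCF} remain true?
\end{problem}

There is a Kodaira-Spencer map $\kappa_L:T_L\CF\to H^1(X,\ad\CE_L)$, recalled in Section~\ref{SectGen}, whose target plays the role of the normal space to the stratum. We call a subvariety $Z$ \emph{transversal to the Newton stratification} at $L$ if $\kappa_L$ is surjective on $T_LZ$. Some points must be excluded, since an algebraic point which is not weakly admissible is not transversal. Our main result is that finitely many conditions of bounded degree, with parameters in $E$, account for all failures of transversality, for all $Z$ at once.

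\begin{theorem}\label{ThmMain}
There is an integer $N$, depending only on $J$ and $\CF$, with the following property. Let $L\in\CF(C)$ lie on no hypersurface of degree $N$ in $\CF$ which is defined over $E$. Let $Z$ be any closed subvariety of $\CF_\Kb$ containing $L$. Then
\begin{enumerate}
\item $Z$ is transversal to the Newton stratification at $L$,
\item $\trdeg L\ge d(L)$,
\item if $L$ lies in the closure of a stratum $\mathcal S$, then it lies in the closure of $\mathcal S\cap Z^\an$.
\end{enumerate}
The bound (b) is optimal: every $L\in\CF(C_0)$ is a limit of points $L'$ of its own stratum with $\trdeg L'\le d(L)$.
\end{theorem}

The hypothesis on $L$ defines a dense open subspace $\CF^\an_\gen\subset\CF^\an$, namely the preimage of Drinfeld's space under the $N$-uple embedding. Inside it, a subvariety of dimension $n$ misses all strata of codimension greater than $n$.

For $G=\GL_h$ and $b=1$, the points $L$ are the Hodge-Tate filtrations of Barsotti-Tate groups over $\CO_C$, by Scholze and Weinstein \cite{SW}. Then (b) bounds the transcendence degree of the Hodge-Tate periods from below by $\sum_{i<j}|\lambda_i-\lambda_j|$, where the $\lambda_i$ are the Newton slopes of the special fiber. In Hartl's example no hypersurface has to be removed.

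\begin{theorem}\label{ThmGrass}
Let $\CF=\Grass(2,5)$ be the flag variety of an isoclinic Barsotti-Tate group of height $5$ and dimension $3$. Every point of transcendence degree at most $4$ is admissible. For a closed subvariety $Z\subset\CF_{K_0}$, the space $Z^\an$ lies in the image of the period morphism if and only if $Z$ has codimension at least two.
\end{theorem}

The closest earlier work is that of Howe and Klevdal \cite{HK}. They use Banach-Colmez tangent spaces to define exceptional intersections with subvarieties over $p$-adic fields, and they formulate an Ax-Schanuel conjecture for local Shimura varieties at infinite level. Our theorem concerns the strata outside the admissible locus. Intersections of $C$-analytic manifolds with Banach-Colmez spaces are studied by Howe and Li \cite{HL}.

The model for our proof is the fact that a rational curve through a very general point is free \cite[II.3]{Kollar}. Theorem~\ref{ThmCotangent} is an analogue for $X$, with a logarithmic condition at $\infty$. Galois conjugation takes the place of the deformations of the curve.

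\section{Some facts on the Fargues-Fontaine curve}\label{SectCurve}

We refer to \cite{FF} and \cite[Chapter II]{FS} for the following. Let $B$ be the Fr\'echet algebra attached to $C^\flat$. Then $X=\operatorname{Proj}\bigoplus_nB^{\phi=p^n}$ is a Dedekind scheme with $H^0(X,\CO)=\Qp$. Let $\CK$ be its function field. Closed points have degree one, and principal divisors have degree zero. The closed points correspond to the lines in $U:=B^{\phi=p}$, and every element of $B^{\phi=p^n}$ with $n>0$ is a product of elements of $U$. The map $u\mapsto\log[1+u]$ is a homeomorphism $\fm_{C^\flat}\to U$.

The element $t\in U$ defines the point $\infty$, with completed local ring $\BdR^+$ and residue map $\theta:\BdR^+\to C$. Since $\phi$ fixes $\CK$ and $K_0^{\phi=1}=\Qp$, the subfields $\CK$ and $K_0$ of $\BdR$ are linearly disjoint over $\Qp$.

Every vector bundle is a sum of stable bundles $\CO(\lambda)$, and slopes add in tensor products. A bundle has slopes $\ge0$ if and only if its $H^1$ vanishes, if and only if its global sections span its generic fiber. It has slopes $\le0$ if and only if its $H^0$ is finite dimensional.

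The adic curve is obtained from a closed annulus, containing $\infty$ in its interior, by identifying the two boundary circles. Let $R$ and $R'$ be the Banach algebras of the annulus and of the circle, and let $r_1,r_2:R\to R'$ be the two restrictions. The cohomology of a coherent sheaf $\CE$ is computed by
\begin{equation}\label{EqCech}
r_2-r_1:\;\CE(R)\longrightarrow\CE(R').
\end{equation}
In particular $H^0(X,\CE)$ is a $\Qp$-Banach space, functorially in $\CE$, and subsheaves give closed subspaces.

\begin{lemma}\label{LemClosed}
Let $\psi:\CE\to\CE'$ be a morphism from a vector bundle to a coherent sheaf. If $H^0(\psi)$ has finite dimensional kernel, it maps closed subspaces to closed subspaces.
\end{lemma}

\begin{proof}
We may assume that $\psi$ is surjective. Its kernel has slopes $\le0$, so it embeds in some $\CO^a$. Pushing out gives $0\to\CO^a\to\CE''\to\CE'\to0$ with $\CE\subset\CE''$. Now $H^0(\CE)$ is closed in $H^0(\CE'')$, and $H^0(\CE')$ is the quotient of $H^0(\CE'')$ by a finite dimensional subspace.
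\end{proof}

\begin{definition}
A torsion free quasi-coherent sheaf is \emph{positive} if it is a filtered union of vector bundles with slopes $>0$. The zero sheaf is positive.
\end{definition}

Positivity is preserved by sums, by extensions, and by tensor product with a bundle of slopes $\ge0$. It passes to the target of a generically surjective map of torsion free sheaves. A non-zero coherent quotient of a positive sheaf has positive degree. All this follows from the case of bundles.

A torsion free sheaf $\CE$ of finite rank therefore has a largest positive subsheaf $\CE^+$, which is saturated. The coherent subsheaves of $\CE/\CE^+$ have degree $\le0$. One of full rank and maximal degree must be the whole sheaf. So $\CE/\CE^+$ is a vector bundle with slopes $\le0$.

\section{Galois orbits}

The arithmetic input is that a Galois orbit cannot stay close to $\Qp$-rational directions. This is a non-linear variant of Sen's theorem that a $C_0$-admissible representation has finite inertia, and the proof adapts his ramification arguments \cite{Sen72,Sen73}. We normalize $|p|=p^{-1}$ and use the maximum norm.

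\begin{proposition}\label{PropOrbit}
Let $K/K_0$ be finite and $z\in C_0^m$. Assume that
\[
\dist(\sigma z-z,\mathbb{Q}_p^m)\;\le\;p^{-6}\,\|\sigma z-z\|
\]
for all $\sigma$ in the absolute Galois group $G_K$. Then $z\in K^m$.
\end{proposition}

\begin{proof}
For $n\in\BZ$ let $M_n$ be the fixed field of the open subgroup $\{\sigma:\|\sigma z-z\|\le p^{-n}\}$. Then $M_n=K$ for $n\ll0$, and we must show that $M_{n+1}=M_n$ for all $n$. By assumption, $\sigma\mapsto p^{-n}(\sigma z-z)$ defines a homomorphism
\[
\psi_n:\;G_{M_n}\longrightarrow(\BZ/p^6)^m .
\]
For $j\le6$ the kernel of $\psi_n\bmod p^j$ is $G_{M_{n+j}}$.

All extensions here are totally ramified. We divide upper ramification breaks by the absolute ramification index of the base field. The breaks $b_1<b_2<\cdots$ of a cyclic $p$-extension satisfy $b_{i+1}\ge\min(pb_i,b_i+1)$ by \cite{Marshall,Maus}, hence
\begin{equation}\label{EqBreaks}
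b_{i+1}\;\ge\;b_i+\min(b_i,1).
\end{equation}

Suppose that $M_{n+1}\ne M_n$, and let $\epsilon_n>0$ be the largest break of $M_{n+1}/M_n$. Let $c_j$ be the largest break of $M_{n+j}/M_n$. It is the maximum of the breaks of the coordinates of $\psi_n\bmod p^j$. If such a coordinate is non-zero, its order is multiplied by $p$ on passing to $j+1$. So \eqref{EqBreaks} gives $c_{j+1}\ge c_j+\min(c_j,1)$ for $1\le j\le5$. Beyond $c_2$, the Herbrand function of $M_{n+2}/M_n$ has slope $1$ in our normalization. Therefore $M_{n+3}\neq M_{n+2}$ and
\[
\epsilon_{n+2}\;\ge\;c_3-c_2\;\ge\;\min(2\epsilon_n,1).
\]
After increasing $n$ we may assume that $\epsilon_n\ge1$.

Choose a coordinate $\psi$ of $\psi_n$ whose reduction modulo $p$ has break $\epsilon_n$, and let $w$ be the corresponding coordinate of $p^{-n}z$. Then $\psi$ defines a cyclic extension $M/M_n$ of degree $p^6$, with $b_6\ge6$ by \eqref{EqBreaks}. Its different has valuation at least $(1-\frac1p)b_6\ge3$, so $\operatorname{Tr}\CO_M\subset p^3\CO_{M_n}$. The group $G_M$ fixes $w$ modulo $p^6$. By Ax's theorem \cite{Ax}, whose constant is $p/(p-1)^2\le2$, there is a $w'\in M$ with $w'\equiv w\bmod p^4$. If $\psi(\gamma)=1$, then $\gamma w'-w'\in1+p^4\CO_M$. Taking the trace gives $0\in p^6+p^7\CO_{M_n}$, a contradiction.
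\end{proof}

\section{The cotangent sheaf of the curve}

All differentials in this section are algebraic K\"ahler differentials, and derivations need not be continuous.

\begin{lemma}\label{LemVal}
Let $k\subset F\subset H$ be fields of characteristic zero. Let $v$ be a discrete valuation on $H$, trivial on $k$, with valuation ring $(A,\fm)$. Let $M_F\subset\Omega^1_{H/k}$ be the $A$-module generated by $\dlog F^\times$. Then $M_F=M_H\cap(H\cdot dF)$, and there is an $A$-linear residue map $M_H\to A/\fm$ sending $\dlog f$ to $v(f)$.
\end{lemma}

\begin{proof}
Write $\widehat A=(A/\fm)[[\xi]]$ as a $k$-algebra. Applying $\xi\,\partial/\partial\xi$ and differentiating the coefficients gives an $A$-linear map
\[
M_H\to A/\fm\,\oplus\,\Omega^1_{(A/\fm)/k}\,,\qquad\dlog(\xi^nu)\mapsto(n,\dlog\bar u).
\]
Its first component is the residue. Choose $\pi\in F$ of minimal positive valuation, if $v|_F\ne0$. Choose units $u_i\in F$ lifting a transcendence basis of the residue field of $F$ over $k$. The images of $\dlog\pi$ and the $\dlog u_i$ are linearly independent.

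These elements also generate $M_F/\fm M_F$. Indeed, for a unit $u\in F$ there is a polynomial $P$ over $k[u_i]$ such that $P(u)\in\fm$ and $P'(u)$ is a unit, and $d(P(u))\in\fm M_F$. So $M_F/\fm M_F\to M_H/\fm M_H$ is injective, and $M_H/M_F$ is torsion free.
\end{proof}

\begin{definition}
Let $\Omega$ be the image of $\Omega^1_{X/\Qp}$ in the constant sheaf $\Omega^1_{\CK/\Qp}$. Let $A:=K_0\CK\cap\BdR^+$, and let
\[
M\;\subset\;\Omega^1_{K_0\CK/K_0}\;=\;A\otimes_{\CO_\infty}\Omega^1_{\CK/\Qp}
\]
be the $A$-module generated by $\dlog(K_0\CK)^\times$. We let $\Ol\supset\Omega$ be the sheaf which agrees with $\Omega$ outside $\infty$ and has stalk $M\cap\Omega^1_{\CK/\Qp}$ at $\infty$. For a field $\Qp\subset F\subset\CK$ we denote by $\Omega_F\subset\Omega$ and $\Ol_F\subset\Ol$ the saturated subsheaves with generic fiber $\CK\cdot dF$.
\end{definition}

The rings $\CO_\infty$ and $A$ have the same completion, so $M=A\otimes\Ol_\infty$. Hence a homomorphism $\delta:\Ol_F\to\CO$ is a derivation $F\to\CK$ whose $K_0$-linear extension satisfies
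\begin{equation}\label{EqLog}
v_\infty(\delta g)\ge v_\infty(g)\qquad\text{for all }g\in K_0F .
\end{equation}
The exterior derivative maps $\Omega$ to $\wedge^2\Omega$. It also maps $\Ol$ to $\wedge^2\Ol$, because $d(a\dlog g)=a\dlog a\wedge\dlog g$.

\begin{theorem}\label{ThmCotangent}
Let $F\subset\CK$ be finitely generated over $\Qp$. Then $\Ol_F$ is a vector bundle with slopes $\le0$, and $\Omega_F$ has slopes $<0$.
\end{theorem}

The proof occupies the rest of this section. We first treat a case in which $F$ has only a finite dimensional space of deformations. The general case is then reduced to it by passing to the first integrals of a foliation.

\begin{proposition}\label{PropRigid}
Let $F\subset\CK$ be finitely generated. Assume that there is a map $\rho:\Ol_F\to\CO^m$ with positive kernel whose restriction to $\Omega_F$ is surjective. Then $F=\Qp$.
\end{proposition}

\begin{proof}
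\emph{Step 1. Choice of generators.} Put $V:=\Hom(\Ol_F,\CO)\cong\mathbb{Q}_p^m$. Choose a coherent subsheaf $\Omega'\subset\Ol_F$ of full rank which surjects onto $\CO^m$ with positive kernel. Then $\Hom(\Omega',\CO)=V$. There are non-zero generators $f_1,\dots,f_e$ of $F$ such that
\begin{itemize}
\item[(i)] for $x\ne\infty$ every element of $\Omega'_x$ has the form $\sum a_j\dlog f_j$ with $a_j\in\CO_x$ and $\sum a_jv_x(f_j)\in\fm_x$,
\item[(ii)] $\Omega'_\infty\subset\sum_lA\dlog g_l(f)$ for finitely many polynomials $g_l$ over $K_0$ with $g_l(f)\neq0$,
\item[(iii)] $f_1,\dots,f_m$ are units at $\infty$, and $\delta\mapsto(\theta(\delta f_j))_{j\le m}$ induces $V\otimes C\cong C^m$.
\end{itemize}
Here (i) and (ii) follow from Lemma~\ref{LemVal} and quasi-compactness, since the residue vanishes on $\Omega_x$. For (iii), the same lemma shows that every element of $\Omega_{F,\infty}$ has the form $a\dlog\pi+\sum a_j\dlog u_j$, with $\pi,u_j\in F^\times$, the $u_j$ units at $\infty$, $a_j\in\CO_\infty$ and $a\in\fm_\infty$. As $\rho(\dlog\pi)$ is regular at $\infty$, the vectors $\rho(\dlog u)$ for units $u\in F$ span the fiber $C^m$.

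\smallskip
\emph{Step 2. Deformations of the generators.} Write $f_j=\lambda_j\,t^{n_{0j}}\prod_{i=1}^nx_i^{n_{ij}}$ with $\lambda_j\in\mathbb{Q}_p^\times$. The $x_i\in U$ represent the distinct points other than $\infty$ in the divisors of the $f_j$. Choose continuous linear forms $\ell_i$ on $U$ with $\ell_i(x_i)=1$. Then $w:=(\lambda,x)$ is a point of the affine Banach space $\mathbb{Q}_p^e\times\prod_i\{\ell_i=1\}$, and the same formula defines $f(w')\in\CK^e$ for $w'$ near $w$.

Let $\Sigma$ be the set of $w'$ near $w$ such that $f(w')$ satisfies all polynomial relations of $f$ over $\Qp$, and $v_\infty(g_l(f(w')))\ge v_\infty(g_l(f))$ for all $l$. After clearing denominators, $\Sigma$ is the zero set of a continuous polynomial map $\Phi$ to a finite sum of spaces $B^{\phi=p^a}$ and $\BdR^+/t^a$. Let $V'$ be the kernel of its derivative $d\Phi$ at $w$.

A vector $(\dot\lambda,\dot x)\in V'$ defines a derivation $\delta:F\to\CK$ by
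\[
\delta f_j/f_j\;=\;\dot\lambda_j/\lambda_j+\textstyle\sum_in_{ij}\,\dot x_i/x_i\,,
\]
and $v_\infty(\delta(g_l(f)))\ge v_\infty(g_l(f))$. The function $\dot x_i/x_i$ has at most a simple pole, located at $x_i$. So (i) and (ii) give $\delta\in\Hom(\Omega',\CO)=V$. If $\delta=0$, then no $\dot x_i/x_i$ has a pole. Thus $\dot x_i\in\Qp x_i\cap\ker\ell_i=0$, and then $\dot\lambda=0$. Hence $V'\subset V$.

The map $d\Phi$ is the restriction, to a closed subspace of finite codimension, of the map on sections induced by a morphism of coherent sheaves with source $\CO^e\oplus\CO(1)^n$. By Lemma~\ref{LemClosed} its image is closed. The open mapping theorem now gives, for every $\epsilon>0$,
\begin{equation}\label{EqSecant}
\dist(w'-w'',V')\le\epsilon\,\|w'-w''\|\qquad\text{for all }w',w''\in\Sigma\text{ close enough to }w.
\end{equation}
So a continuous projection to $V'$ is bi-Lipschitz on $\Sigma$ near $w$, and $w$ has a compact neighborhood in $\Sigma$.

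\smallskip
\emph{Step 3. Descent to $C_0$.} Write $x_i=\log[1+u_i]$. We claim that all $u_i$ lie in $C_0^\flat$. Let $H_i\subset C^\flat$ be the completed algebraic closure of $C_0^\flat(u_1,\dots,u_i)$. If the claim fails, take $i$ maximal with $H_i\ne H_{i-1}$.

An isometric automorphism $\sigma$ of $H_i$ over $C_0^\flat$ acts on the period rings of $H_i$, fixing $K_0$ and $t$. If all $\sigma u_j$ are close to $u_j$, then $\sigma f=f(w^\sigma)$ for a point $w^\sigma\in\Sigma$ close to $w$, with components $\sigma x_j/\ell_j(\sigma x_j)$. By Step 2 the elements $\sigma u_i$ obtained in this way lie in a compact set.

Let $H$ be the completion of $H_{i-1}(u_i)$. For $a\in H_{i-1}$ with $|a|<\dist(u_i,H_{i-1})$, the substitution $u_i\mapsto u_i+a$ is an isometric automorphism $\sigma_a$ of $H$. It tends pointwise to the identity as $a\to0$. Approximate $u_1,\dots,u_n$ by elements of a finite separable extension $H(\alpha)$. For small $a$, the transform under $\sigma_a$ of the minimal polynomial of $\alpha$ has a root near $\alpha$. So $\sigma_a$ extends to an isometric automorphism of $H_i$ which moves all $u_j$ as little as we wish. Thus a ball in $H_{i-1}$ is relatively compact. This is false, and the claim follows.

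\smallskip
\emph{Step 4. The Galois action.} Now $w$ and $\Phi$ are defined over $C_0$. The proof of \eqref{EqSecant} applies over $C_0$, with $V'$ replaced by its subspace $V''$ of vectors defined over $C_0$. For $\sigma\in G_{K_0}$ near $1$ we again have $\sigma f=f(w^\sigma)$ with $w^\sigma\in\Sigma$, the cyclotomic character being absorbed in the $\lambda_j$. Moreover $w^\sigma\to w$ as $\sigma\to1$.

Put $z:=(\theta f_j)_{j\le m}\in C_0^m$. By (iii), the derivative of $w'\mapsto(\theta f_j(w'))_{j\le m}$ maps a basis of $V''$ to $C_0$-linearly independent vectors. Let $W$ be their $\Qp$-span. By \eqref{EqSecant}, as $\sigma\to1$ the norms $\|\sigma z-z\|$ and $\|w^\sigma-w\|$ are comparable, and $\dist(\sigma z-z,W)=o(\|\sigma z-z\|)$.

Choose a matrix in $\GL_m(C_0)$ which maps $W$ into $\mathbb{Q}_p^m$, and approximate it by $\gamma\in\GL_m(\Kb)$. Then $\gamma z$ satisfies the hypothesis of Proposition~\ref{PropOrbit} for a large enough finite extension $K/K_0$. Hence $z$, and with it $w$ and $f$, is fixed by an open subgroup of $G_{K_0}$. Since $\BdR^{G_K}=K$ for all such $K$, the $f_j$ are algebraic over $K_0$. By linear disjointness they are algebraic over $\Qp$. So they have no poles and lie in $\Qp$.
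\end{proof}

For the next two lemmas let $\Lambda$ be $\Omega$ or $\Ol$, let $F\subset\CK$ be any subfield containing $\Qp$, and let
\[
0\to\CA\to\Lambda_F\to Q\to0
\]
be exact, with $Q$ a vector bundle of rank $r$. Choose $y_1,\dots,y_r\in F$ such that the $dy_i$ form a basis of the generic fiber of $Q$. Define derivations $\partial_i:F\to\CK$ by $df\equiv\sum_i\partial_i(f)\,dy_i$ modulo $\CA$. Let $F^\partial$ be the field generated by $F$ and the $\partial_iF$.

\begin{lemma}\label{LemForms}
\begin{enumerate}
\item The rule $(\sum a_j\,df_j)\otimes\partial\mapsto\sum\partial(f_j)\,da_j$ defines a generically surjective morphism $\CA\otimes Q^\vee\to\Lambda_{F^\partial}/\Lambda_F$.
\item If $F^\partial=F$, the exterior derivative induces an $\CO$-linear map $\CA\to\wedge^2Q$. If this map is zero, the $\partial_i$ commute.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Lambda/\Lambda_F$ is flat, $\wedge^2\Lambda$ has a filtration with the flat graded pieces $\wedge^2\Lambda_F$, $(\Lambda/\Lambda_F)\otimes\Lambda_F$ and $\wedge^2(\Lambda/\Lambda_F)$. The image of $d\Lambda_F$ in the last piece vanishes generically, hence everywhere. So $d$ induces a map $\CA\to(\Lambda/\Lambda_F)\otimes Q$. It is $\CO$-linear and given by the stated rule. The generic fiber of $\CA$ is spanned by the forms $\omega_f:=df-\sum\partial_i(f)\,dy_i$, and $\omega_f\otimes\partial_i$ is sent to $-d(\partial_if)$. This proves (a).

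In (b), the $\CO$-linear map $d:\CA\to\wedge^2(\Lambda/\CA)$ sends $\omega_f$ to $\sum_{i,j}\partial_j\partial_i(f)\,dy_i\wedge dy_j$. So it lands in the saturated subsheaf $\wedge^2Q$, and the last assertion follows too.
\end{proof}

The following is the slope argument for the algebraicity of leaves, due to Bogomolov-McQuillan \cite{BM} and Bost \cite{Bost}, transposed to $X$.

\begin{lemma}\label{LemBost}
Assume that $\Lambda=\Omega$, that $F^\partial=F$, that the $\partial_i$ commute, and that $Q$ has slopes $<0$. Let $\fc\subset F$ be the common kernel of the $\partial_i$. If $D$ is an effective divisor and $e_1,\dots,e_n\in F\cap H^0(X,\CO(D))$ are linearly independent over $\fc$, then
\[
n\;\le\;2\,(2r\deg D+1)^r .
\]
Consequently $F$ is algebraic over $\fc(y_1,\dots,y_r)$.
\end{lemma}

\begin{proof}
We may assume $r>0$. Let $\CV_j\subset\CV_0:=\CO^n$ be the saturated subsheaf whose generic fiber is defined by the equations $\sum_la_l\,\partial^\alpha e_l=0$ for $|\alpha|<j$. The solutions in $F^n$ of all these equations form a space stable under the $\partial_i$. A non-zero solution with minimal support and one entry equal to $1$ would lie in $\fc^n$, which is impossible. So $\CV_j=0$ for $j\gg0$.

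The rank $n_j$ of $\CV_j/\CV_{j+1}$ is at most the number of $\alpha$ with $|\alpha|=j$. Also $\CV_0/\CV_1\subset\CO(D)$. For $j\ge1$ consider the $\CO$-linear map $d:\CV_j\to(\CV_0/\CV_j)\otimes\Omega$. It lands in $(\CV_0/\CV_j)\otimes\Omega_F$, because $\CV_j$ is generically spanned by vectors $a\in F^n$. Its projection to $(\CV_0/\CV_j)\otimes Q$ sends such an $a$ to $\sum\partial_i(a)\otimes dy_i$. For $|\alpha|<j$ we have
\[
\textstyle\sum_l\partial_i(a_l)\,\partial^\alpha e_l\;=\;-\sum_la_l\,\partial_i\partial^\alpha e_l\,.
\]
Hence we obtain an injection $\CV_j/\CV_{j+1}\hookrightarrow(\CV_{j-1}/\CV_j)\otimes Q$.

The slopes of $Q$ are at most $-1/r$, so those of $\CV_j/\CV_{j+1}$ are at most $\deg D-j/r$. Since $\deg\CV_0=0$, we get $\sum j\,n_j\le rn\deg D$. Therefore the indices $j\le2r\deg D$ contribute at least half of $n=\sum n_j$, which gives the bound.

Finally let $f\in F$. The number of monomials of degree $\le k$ in $f,y_1,\dots,y_r$ grows like $k^{r+1}$, while their poles are bounded by a divisor of degree $O(k)$. For large $k$ they are dependent over $\fc$. As the $y_i$ are algebraically independent over $\fc$, the element $f$ is algebraic over $\fc(y_1,\dots,y_r)$.
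\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmCotangent}]
Put $\CI_F:=(\Ol_F)^+$ and $P_F:=\Ol_F/\CI_F$. This is a bundle with slopes $\le0$. Call a finitely generated extension $F\subset F'\subset\CK$ \emph{rigid} if $\Ol_{F'}/\Ol_F$ is positive. This notion is transitive, and it suffices to prove the theorem for some rigid extension of $F$.

If $F'/F$ is rigid, the kernel of $P_F\to P_{F'}$ has degree $\le0$, and its cokernel is zero or has positive degree. So $\deg P_F\le\deg P_{F'}\le0$, and the first inequality is strict unless the map is surjective. Replace $F$ by a rigid extension for which the degree is maximal and, subject to this, the rank is minimal. Then $P_{F'}=P_F=:P$ for all rigid $F'/F$. The image of $\Omega_{F'}$ in $P$ has finite colength and grows with $F'$. After another replacement it is a fixed subsheaf $P^\circ$.

Let $\CO^m$ be the part of slope zero of $P^\circ$. Then $Q:=P^\circ/\CO^m$ has slopes $<0$. The sheaf $Q^{\log}:=P/\CO^m$ has no subsheaf of positive degree, so it is a bundle with slopes $\le0$. For rigid $F'/F$ let
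\[
\CA_{F'}:=\ker(\Omega_{F'}\to Q)\qquad\text{and}\qquad\CA^{\log}_{F'}:=\ker(\Ol_{F'}\to Q^{\log}).
\]
These sheaves have the same generic fiber, and
\begin{equation}\label{EqA}
\CA_{F'}/(\CA_{F'}\cap\CI_{F'})\;=\;\CA^{\log}_{F'}/\CI_{F'}\;=\;\CO^m .
\end{equation}
Fix $y_1,\dots,y_r\in F$ as above. The resulting derivations $\partial_i$ on the fields $F'$ are compatible.

We claim that $F'':=(F')^\partial$ is rigid over $F'$. Apply Lemma~\ref{LemForms}(a) with $\Lambda=\Ol$. The saturation of the image of $\CI_{F'}\otimes(Q^{\log})^\vee$ in $\Ol_{F''}/\Ol_{F'}$ is positive. By the same lemma with $\Lambda=\Omega$ and by \eqref{EqA}, the quotient by this saturation receives a generically surjective map from $\CO^m\otimes Q^\vee$. So it is positive too, and the claim follows.

Iterating gives a tower of rigid extensions of $F$. Its union $F_\infty$ is the smallest field containing $F$ and stable under the $\partial_i$. We write $\CI,\CA,\CA^{\log}$ for the unions of the sheaves along the tower. The map $\CA^{\log}\to\wedge^2Q^{\log}$ of Lemma~\ref{LemForms}(b) kills the positive sheaf $\CI$. So the map $\CA\to\wedge^2Q$ factors through $\CO^m$, and hence vanishes. Thus the $\partial_i$ commute.

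By Lemma~\ref{LemBost}, $F_\infty$ is algebraic over $\fc(y_1,\dots,y_r)$, where $\fc$ is its field of constants. Choose a finitely generated $\fc'\subset\fc$ such that $F\fc'$ is finite over $\fc'(y_1,\dots,y_r)$. Then $F\fc'$ is stable under the $\partial_i$, so it equals $F_\infty$. In particular $F_\infty$ and $\fc$ are finitely generated. Comparing ranks gives $\Omega_\fc=\CA$ and $\Ol_\fc=\CA^{\log}$.

By \eqref{EqA}, Proposition~\ref{PropRigid} applies to $\fc$. So $\fc=\Qp$ and $\CA^{\log}=0$. We conclude that $\Ol_F\subset Q^{\log}$ and $\Omega_F\subset Q$.
\end{proof}

\section{The construction of $\CF^\an_\gen$}\label{SectGen}

Let $\fj$ be the Lie algebra of $J$. Since $b$ is basic, $\ad\CE_b=\fj\otimes\CO=:\fj_X$. Let $L\in\CF(C)$, let $\fp_L\subset\fj_C$ be the Lie algebra of its stabilizer, and put $\fj_L:=\ad\CE_L$. This bundle agrees with $\fj_X$ outside $\infty$. Since $\mu$ is minuscule, there is a decomposition $\fj\otimes\BdR^+=\fj_1\oplus\fj_0\oplus\fj_{-1}$ with $\fj_1\oplus\fj_0$ lifting $\fp_L$, such that the completion of $\fj_L$ at $\infty$ is $t^{-1}\fj_1\oplus\fj_0\oplus t\,\fj_{-1}$. Hence $\fj_X\subset\fj_L(\infty)$ and
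\[
(\fj_L+\fj_X)/\fj_L\;=\;\fj_C/\fp_L\;=\;T_L\CF .
\]
The Kodaira-Spencer map $\kappa_L:T_L\CF\to H^1(X,\fj_L)$ is the resulting boundary map.

Let $\fp\subset\fj_\CK$ be the generic fiber of the part of $\fj_L$ with slopes $\ge0$. By the classification of $G$-bundles \cite{Fargues} it is a parabolic subalgebra. So it defines a morphism
\[
s:\;X\longrightarrow\Par
\]
to the projective $\Qp$-scheme of parabolic subgroups of $J$. Let $Y\subset\Par$ be the closure of its image, and let $F\subset\CK$ be the function field of $Y$. Since $\Qp$ is algebraically closed in $\CK$, the variety $Y$ is geometrically integral. Its tangent space at the generic point of $X$ is a subspace $T_Y\subset\fj_\CK/\fp$.

We use the following bundles with generic fiber $\fj_\CK/\fp$. The image of $\fj_X$ is $\CT:=s^*T_{\Par}$. The image $\CN$ of $\fj_L$ has slopes $<0$ and degree $-d(L)$. For a subspace $S\subset T_L\CF$, let $\fj_S\subset\fj_L+\fj_X$ be its preimage and let $\CN_S$ be the image of $\fj_S$. Then
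\begin{equation}\label{EqDeg}
\deg\CN_S\le\dim S-d(L)\qquad\text{and}\qquad\CT\subset\CN_{T_L\CF}\subset\CN(\infty).
\end{equation}
The kernel of $\fj_S\to\CN_S$ has slopes $\ge0$. So $\kappa_L$ is surjective on $S$ if and only if $\CN_S$ has slopes $\ge0$.

\begin{proposition}\label{PropKey}
Let $L\in\CF(C)$ be arbitrary and put $S:=T_LZ_L$.
\begin{enumerate}
\item $\CT\cap T_Y$ has slopes $>0$.
\item $\CN_S\cap T_Y$ has slopes $\ge0$.
\item The anticanonical degree of $Y\subset\Par$ is bounded in terms of $J$ alone.
\end{enumerate}
\end{proposition}

\begin{proof}
The map $s^*\Omega^1_{\Par}\to\Omega_F$ dualizes to a map $\Omega_F^\vee\to\CT\cap T_Y$ which is generically bijective. So (a) follows from Theorem~\ref{ThmCotangent}.

By the same theorem, the elements $\delta\in\Hom(\Ol_F,\CO)$ span $T_Y$. Each of them is a section of $\CT$. For (b) it is enough to show that $\delta$ lies in $\CN_S$ at $\infty$. Put $y:=s(\infty)\in\Par(C)$. The value of $\delta$ at $\infty$ is the tangent vector $g\mapsto\theta(\delta(s^*g))$ at $y$. By \eqref{EqLog} it kills every local function on $\Par_{K_0}$ which vanishes at $y$. So it comes from a $K_0$-derivation of the residue field of $y$. Extend this to a derivation $\partial$ of $C$. The value of $\delta$ is then $\partial y$.

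As $\partial$ kills $\Kb$, the vector $(\partial y,\partial L)$ is tangent to every subvariety of $\Par\times\CF$ over $\Kb$ which contains $(y,L)$. In particular $\partial L\in S$. The $J$-orbit of $(y,L)$ is also defined over $\Kb$, because there are only finitely many orbits. So there is a $\xi\in\fj_C$ which induces $\partial y$ at $y$ and $\partial L$ at $L$. A lift of $\xi$ to $\fj\otimes\CO_\infty$ lies in $\fj_S$. Its image in $\CT_\infty$ differs from $\delta$ by an element of $\fm_\infty\CT_\infty\subset\CN_\infty$. This proves (b).

For (c) let $\mathcal H:=\det T_{\Par}$, which is very ample, and let $r:=\dim Y$. By \eqref{EqDeg} we have $\deg s^*\mathcal H\le\dim\CF\le\dim J$. Apply Lemma~\ref{LemBost} with $\CA=0$, $Q=\Omega_F$ and $\fc=\Qp$. It gives $h^0(Y,\mathcal H^k)\le2(2rk\dim J+1)^r$ for all $k\geq 1$, which bounds the degree.
\end{proof}

\begin{lemma}\label{LemN}
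There is an integer $N$ with the following property. Every geometrically integral $Y\subset\Par$ over $\Qp$ satisfying the bound of Proposition~\ref{PropKey}(c) has a resolution $q:\widetilde Y\to Y$ such that, for all $L\in\CF(C)$ outside one hypersurface of degree $N$ over $E$, the map
\begin{equation}\label{EqKleiman}
T_y\widetilde Y\oplus\fp_L\;\longrightarrow\;T_{q(y)}\Par
\end{equation}
is surjective for all $y\in\widetilde Y(C)$.
\end{lemma}

\begin{proof}
Geometrically integral subvarieties of bounded degree have only finitely many Hilbert polynomials \cite{Grothendieck}. So they are parametrized by a $\Qp$-scheme $T$ of finite type. After stratifying $T$, the universal family has a resolution which is smooth and projective over $T$ and birational on each fiber.

The pairs $(\tau,L)$ for which \eqref{EqKleiman} fails to be surjective at some $y$ form a closed subset $\Delta\subset T_E\times\CF$. The stabilizer of $L$ has finitely many orbits on $\Par$. By Kleiman's theorem \cite{Kleiman}, for general $L$ they are all transversal to a given $\widetilde Y$. So no fiber $\Delta_\tau$ is all of $\CF$. Cover $T$ by finitely many affine open sets, and choose $N$ such that over each of them $\Delta$ is cut out by forms of degree $N$.
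\end{proof}

We define $\CF^\an_\gen$ by means of this $N$.

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
\emph{Parts (a) and (b).} Put $S:=T_LZ_L\subset T_LZ$. Its dimension is $\trdeg L$. The morphism $s$ lifts to $\widetilde Y$, because $X$ is a Dedekind scheme dominating $Y$. The pullback of the tangent bundle of $\widetilde Y$ maps to $\CT\cap T_Y$, and the preimage of $\fp_L$ in $\fj_X$ maps to $\CN$. So \eqref{EqKleiman} at $\infty$ and Nakayama's lemma give
\[
\CT\;\subset\;\CN+(\CT\cap T_Y).
\]
Therefore $\CN_S/(\CN_S\cap T_Y)$ contains the image of $\CT$. This image is globally generated and has full rank, so $\CN_S/(\CN_S\cap T_Y)$ has slopes $\ge0$. By Proposition~\ref{PropKey}(b), $\CN_S$ has slopes $\ge0$ as well. This proves (a), and (b) follows from \eqref{EqDeg}.

\smallskip
\emph{A versality statement.} Let $L\in\CF(C)$ be arbitrary, and let $\CG$ be the group scheme of automorphisms of $\CE_L$. We use the rings $R,R'$ of Section~\ref{SectCurve}. Regluing $\CE_L$ along the circle by $u\in\CG(R')=J(R')$ gives a bundle $\CE^u$. Replacing $u$ by $r_1(g)^{-1}u\,r_2(g)$ with $g\in\CG(R)$ does not change its isomorphism class. For $\gamma\in J(R)$ we have $\CE_{\gamma(\infty)L}\cong\CE^u$ with $u=r_1(\gamma)^{-1}r_2(\gamma)$.

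The map $\gamma\mapsto\gamma(\infty)L$ is a submersion of $\Qp$-Banach manifolds. A local section through $1$ gives an analytic map $L'\mapsto u(L')$ with $u(L)=1$ and $\CE_{L'}\cong\CE^{u(L')}$. By \eqref{EqCech} its derivative induces $\kappa_L$, up to sign. Now let $a$ be an analytic map from a ball in $C^n$ to $\CF(C)$, with $a(0)=L$ and $\kappa_L\circ da$ surjective. Then
\[
\Psi_a:\;(g,z)\longmapsto r_1(g)^{-1}\,u(a(z))\,r_2(g)
\]
is a submersion to $\CG(R')$ at $(1,0)$. So every $\CE^u$ with $u$ near $1$ is isomorphic to some $\CE_{a(z)}$ with $z$ near $0$.

\smallskip
\emph{Part (c).} By (a) we may take for $a$ a chart of $Z_L$ at its smooth point $L$. By semicontinuity and \cite[Theorem 1.1]{Viehmann}, the bundle $\CE'$ defining $\mathcal S$ is a generization of $\CE_L$ in the stack of $G$-bundles. Split the Harder-Narasimhan filtration of $\CE_L$, and let $\mathcal U\subset\CG$ be the unipotent subgroup whose Lie algebra is the part of $\fj_L$ with negative slopes. By \cite[Theorem V.3.7]{FS}, after enlarging $C$, every generization of $\CE_L$ is its twist by a $\mathcal U$-torsor. Such a torsor is trivial over $R$, so $\CE'\cong\CE^u$ with $u\in\mathcal U(R')$. Conjugation by the values of the slope cocharacter at suitable powers of $p$ contracts $u$ to $1$. Hence $\CE'$ occurs at points of $Z_L(C)$ arbitrarily close to $L$.

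\smallskip
\emph{Optimality.} Take $C=C_0$. We first find a subspace $S$ of dimension $d(L)$ on which $\kappa_L$ is surjective. Start with $S=0$. Suppose that the largest quotient $\mathcal Q$ of $\CN_S$ with negative slopes is non-zero. Since $\CN_{T_L\CF}\supset\CT$ has slopes $\ge0$, adding a suitable vector to $S$ enlarges $\mathcal Q$ by length one. The enlarged bundle has slopes $\le0$, so the degree of the negative quotient rises by one. After $d(L)$ steps this quotient is zero.

In an open cell $\mathbb A^{\dim\CF}\subset\CF_\Kb$ containing $L$, let $a$ be an affine linear parametrization of $L+S$. Approximate $a$ by an affine linear map $a'$ with coefficients in $\Kb$. The implicit function theorem with parameters shows that $\Psi_{a'}$ takes the value $1$ at a point $(g,z)$ near $(1,0)$. Then $L':=a'(z)$ is close to $L$, and it satisfies $\CE_{L'}\cong\CE_L$ and $\trdeg L'\le d(L)$.
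\end{proof}

\begin{example} (Proof of Theorem~\ref{ThmGrass}.)
Here $J$ is the unit group of a division algebra and $\CE_b=\CO(3/5)$. By \cite[Theorem 3.5 and Example 3.6]{Hartl}, a point $L$ lies outside the image of the period morphism if and only if $\CE_L\cong\CO(1/2)\oplus\CO(-1/3)$. In that case $\CN\cong\CO(-5/6)$.

Since $J$ has no proper parabolic subgroup over $\Qp$, we have $\dim Y>0$. By Proposition~\ref{PropKey}(a), $\CT\cap T_Y$ is a subsheaf of positive degree of the stable bundle $\CN(\infty)\cong\CO(1/6)$. So it has full rank. Proposition~\ref{PropKey}(b) and \eqref{EqDeg} now give $\trdeg L\ge5$. Thus all points of a subvariety of codimension at least two are admissible.

Conversely let $Z$ be a hypersurface, given by a form $P$ of degree $n$ over $K_0$ in the Pl\"ucker coordinates. Choose a non-zero map $\CO(1/2)\to\CO(3/5)$. It is a $5\times2$ matrix $\Gamma$ with entries in $B^{\phi^{10}=p}$. By stability it is injective with saturated image. So for every untilt $\theta':B\to C'$ of $C^\flat$, the columns of $\theta'(\Gamma)$ span a plane, and this plane is not admissible by \emph{loc.\ cit.}

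It remains to see that $g:=P(\wedge^2\Gamma)\in B$ has a zero. An element without zeros is a unit of $B$, and the units lie in $W(C^\flat)[\frac1p]$; see \cite[Chapters 1--3]{FF}. If $g$ were a unit, its Frobenius translates would span an isocrystal of slope $n/5>0$ inside $W(C^\flat)[\frac1p]$. This is impossible, because $\phi$ preserves the $p$-adic valuation of that field. So $Z^\an$ contains a non-admissible point.
\end{example}

\begin{remark} (on the points outside $\CF^\an_\gen$.)
Proposition~\ref{PropKey} holds for every $L$. If $\CE_L$ is not semistable and $-\lambda$ is the largest slope of $\CN$, it gives
\[
\trdeg L\;\ge\;-\deg(\CN\cap T_Y)\;\ge\;\lambda\cdot\dim Y .
\]
For $\trdeg L=0$ this says that the Harder-Narasimhan parabolic of $\CE_L$ comes from a parabolic subgroup of $J$ over $\Qp$. That is the key step in the proof of Theorem~\ref{ThmCF} given in \cite{FF}. In general the varieties $Y$ of bounded degree take the place of these rational parabolics. They resemble the accumulating subvarieties which account for non-free rational curves in the work of Lehmann and Tanimoto \cite{LT}.
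\end{remark}

\end{document}
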